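\documentclass{amsproc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bi}{\mathbf i}
\newcommand{\bs}{\mathbf s}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathsf T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rk}{Remark}[section]
\newtheorem{ap}{Assumption}[section]
\allowdisplaybreaks

\begin{document}

\title[Long-time behavior of the 3D SNLSE]{Three Dimensional Stochastic Nonlinear Schr\"odinger Equation: Global Regularity, Sobolev Growth and Kinetic Limit}
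\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60H15; Secondary 35Q55, 35B40, 82C40}
\keywords{stochastic nonlinear Schr\"odinger equation, regularity estimate, growth of Sobolev norms, local equilibrium, wave kinetic equation.}

\begin{abstract}
We determine the long-time behavior of the cubic stochastic nonlinear Schr\"odinger equation on $\mathbb T^3$ with a smooth conservative noise, which may consist of only eight Brownian motions. For smooth deterministic data and weak coupling of either sign, with probability close to one, the solution is globally smooth and its $H^\alpha$-norm is asymptotic to a deterministic multiple of $t^{\alpha/2}$. The nonlinearity never becomes negligible: the rescaled Fourier spectrum converges pathwise, as $t\to\infty$, to the self-similar solution of a wave kinetic equation with diffusion. The torus, the noise and the coupling stay fixed in this limit. The proof has two ingredients. One is a coercivity estimate for the moment equations of the linear flow, by which the noise restores Gaussian statistics much faster than collisions act. The other is a second order expansion on short time windows, which can be restarted indefinitely.
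\end{abstract}

\maketitle

\section{Introduction}
We study the stochastic nonlinear Schr\"odinger equation (SNLSE)
\begin{equation}\label{snls}
du=\bi\Delta u\,dt+\bi\lambda|u|^2u\,dt+\bi u\circ dW(t),\qquad u(0)=\varPsi,
\end{equation}
on $\mathbb T^3=(\mathbb R/2\pi\Z)^3$, a model for waves in a randomly fluctuating medium. The datum is smooth and deterministic, with unit $L^2$-norm. The equation is focusing for $\lambda>0$ and defocusing for $\lambda<0$, and small $|\lambda|$ is equivalent to small data. The noise $W$ is real, spatially homogeneous and has finitely many Fourier modes, of amplitudes $c_q$. The product is of Stratonovich type, so the mass is conserved.

Well-posedness of SNLSEs in the energy space is studied in \cite{BD03,BM14,CM19}. Their numerical analysis requires bounds in higher Sobolev norms, which were obtained in one dimension in \cite{CHL17}. Cui \cite{Cui} identified such bounds as a main obstacle in higher dimensions. On bounded time intervals he controlled the double logarithm of the $H^2$-norm in dimension two, and proved pathwise regularity on manifolds for a noise that is smoother in time. Our first motivation is to find the true size of these norms, which dictates the resolution of any long computation. Growth rates are known for linear equations with random potentials \cite{EKS03,HSS}, and for special solutions of the deterministic equation on $\mathbb T^2$ \cite{Chen}. For the nonlinear equation with a random potential, Duca and Nersesyan \cite{DN} proved almost sure unboundedness, without a rate. In the focusing case even global existence is in question. The noise supplies energy at a constant rate, so small data do not stay small in $H^1$, and on $\mathbb R^3$ it can cause blow-up \cite{BD05}.

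The second motivation comes from wave turbulence. At time $t$ the noise has spread the mass over frequencies of size $N=\sqrt t$. Four-wave collisions then act at the rate $\lambda^2N^{-2}=\lambda^2/t$, which is not integrable. So the solution goes through infinitely many kinetic times, however small $\lambda$ is. The wave kinetic equation was derived by Deng and Hani \cite{DH23,DH} for random data; see \cite{ST,GH,DKMV} for equations with noise. Those results concern a limit in which the box grows and the coupling vanishes. Kinetic equations that combine collisions with diffusion are used for driven disordered Bose gases \cite{GRC}. To our knowledge, no wave kinetic equation has been shown to describe one fixed nonlinear Schr\"odinger equation as $t\to\infty$.

We prove such a result for \eqref{snls}. Put $\gamma=\sum_qc_q^2$ and $\mathcal A=\frac12\sum_qc_q^2(q\cdot\nabla)^2$, and consider on $\mathbb R^3$ the equation
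\begin{equation}\label{wke}
\partial_tf=\mathcal Af+\kappa\lambda^2\CC(f),\qquad \kappa=\frac{2\pi}{\zeta(3)}\sum_{j\ge1}\frac{\coth(\pi\gamma/j)}{j^3},
\end{equation}
where $\CC(f)(\xi)=\iint\RR(f;\xi,a,b)\,\boldsymbol\delta(a\cdot b)\,da\,db$ and
\[
\RR(f;\xi,a,b)=f_{\xi+a}f_{\xi+b}(f_{\xi+a+b}+f_\xi)-f_\xi f_{\xi+a+b}(f_{\xi+a}+f_{\xi+b}).
\]
For small $|\lambda|$ it has a self-similar solution $t^{-3/2}\Phi_\lambda(\xi/\sqrt t)$ of mass one. Theorem \ref{main} states that, with probability close to one, the solution of \eqref{snls} is global and its Fourier coefficients satisfy
\[
\sum_k\varphi(k/\sqrt t)|u_k(t)|^2\to\int\varphi\,\Phi_\lambda,\qquad
\frac{\|u(t)\|_{H^\alpha}^2}{t^\alpha}\to\int|\xi|^{2\alpha}\Phi_\lambda .
\]

The proof rests on a separation of time scales. A commutator estimate shows that the linear stochastic flow decorrelates the Fourier modes of any datum in time $\log^2N$ (see Section 2). This keeps $u$ close to a linear solution on short windows (see Section 3). On each window the linear solution reaches a Gaussian local equilibrium, and a second order expansion produces the collision operator (see Section 4). Summing over windows closes a bootstrap for the spectrum (see Section 5).

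The use of a conservative noise to enforce local equilibrium goes back to \cite{OVY}. Closed moment equations for the linear equation on $\mathbb R^d$ are used in \cite{GK,BN} to obtain Gaussian limits at weak noise. We also borrow the arguments of Haraux \cite{Har}, Combes and Thomas \cite{CT} and Nash \cite{Nash}, and the random multilinear estimates of \cite{Bou96,DNY}.

Our contributions are the following.
\begin{itemize}
\item We prove global regularity with high probability for the weakly nonlinear 3D SNLSE, including the focusing case.
\item We find the exact pathwise asymptotics of its Sobolev norms.
\item We derive a wave kinetic equation for infinite time, from deterministic data and with no limit in the parameters.
\end{itemize}

\section{Linear flow: Decorrelation and delocalization}
This section fixes the notation and proves the mixing properties of the linear equation.

\subsection{Preliminaries}
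We give $\mathbb T^3$ measure one, write $e_k=e^{\bi k\cdot x}$ and $\<f,g\>=\int f\bar g$, and identify a function with its Fourier coefficients. The $L^2$-norm is $\|\cdot\|$. On sequences, $\nabla$ denotes nearest neighbor differences.

\begin{ap}\label{noise}
$W=\sum_qc_qe_q\beta_q$. The $\beta_q$ are complex Brownian motions with $\E|\beta_q(t)|^2=t$, independent except that $\beta_{-q}=\bar\beta_q$. The sequence $c_q=c_{-q}\ge0$ has finite support, $c_0=0$, and $c_q>0$ for $q=(1,0,0)$, $(0,1,0)$, $(0,0,1)$, $(1,1,1)$.
\end{ap}

Since $H^j$ is an algebra for $j\ge2$, \eqref{snls} has a unique maximal smooth solution, which continues while its $H^2$-norm is bounded. Let $S(t)=e^{\bi t\Delta}$, and let $U(t,s)$ be the unitary propagator of \eqref{snls} with $\lambda=0$. Let $G_t$ be the heat kernel of $\Delta_Wf(k)=\sum_qc_q^2(f_{k+q}-f_k)$. It\^o's formula and Fourier inversion give, for all $j$ and $B$,
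\begin{equation}\label{heat}
\E|U(t,0)v|_k^2=(G_t*|v|^2)(k),\qquad |\nabla^jG_t(k)|\lesssim t^{-\frac{3+j}2}e^{-B|k|/\sqrt t}\quad(t\ge1).
\end{equation}
Fix an integer $\bs\ge10$ and put $\omega_t(k)=t^{-3/4}\<k/\sqrt t\>^{-\bs}$. There is $C_0\ge1$ such that, if $1\le t_1\le t$, $t/2\le s\le2t$ and $|f|\le\omega_{t_1}^2$, then
\begin{equation}\label{forget}
G_s\le C_0\omega_t^2,\qquad \Big|G_s*f-G_s\sum_kf_k\Big|\le C_0(t_1/t)^{1/2}\omega_t^2 .
\end{equation}
Indeed, use the gradient bound for the part of $f$ in $|k|\le\sqrt t$, and $\omega_{t_1}^2\lesssim(t_1/t)\,\omega_t^2$ elsewhere. We choose $C_0$ so that the same holds for $e^{s\mathcal A}$ on $\mathbb R^3$, and set $A_0=4C_0$ and $R=4A_0^2$.

\emph{Scales.} Multiples of $2\pi$ are called grid times. A period is an interval $J=[t_J,t_J+2\pi]$ with $t_J$ a grid time. For a large parameter $N$ put
\[
\omega=\omega_{N^2},\qquad L=\log^2N,\qquad r=N^\delta,\qquad h=r^3,\qquad\tau=r^{20}.
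\]
Time lengths are rounded up to the grid. The absolute constant $\delta>0$ is so small that every fixed power $\tau^C$ below is at most $N^{1/100}$.

Following \cite{EKY}, we write $Z\prec Z'$ on an event $\EE$ if $\P(\EE\cap\{|Z|>N^\epsilon Z'\})\le C_{\epsilon,B}N^{-B}$ for all $\epsilon,B>0$. Quantities and probabilities that are $O(N^{-B})$ for every $B$ are called negligible. Polynomially many relations $\prec$ hold simultaneously. For variables with polynomially bounded moments, $\prec$ is equivalent to the corresponding bounds on all moments, up to negligible errors. It therefore passes to integrals and conditional expectations. Constants may depend on $W$ and $\bs$, but not on $N$, on $\lambda\in[-1,1]$, or on the time $T$ of Section 3.

\emph{Norms.} Partition $\Z^3$ into cubes $Q$ of side $\lceil N\rceil$, with projections $P_Q$, and put $\varpi_Q=N^{3/2}\max_Q\omega$. Summing over the triples for which $Q_1-Q_2+Q_3$ meets $Q$, we have
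\begin{equation}\label{conv}
\sum(\varpi_{Q_1}\varpi_{Q_2}\varpi_{Q_3})^j\lesssim\varpi_Q^j,\qquad j=1,2.
\end{equation}
Define $\|f\|_X=\sup_Q\|P_Qf\|/\varpi_Q$ and $\|f\|_Y=\sup_k|f_k|/\omega(k)$. Then $\|f\|_X\lesssim\|f\|_Y\lesssim N^{3/2}\|f\|_X$. For a process $v$ on a period $J$, let $v^{(\nu)}=\frac1{2\pi}\int_Je^{-\bi\nu t}S(-t)v\,dt$, $\nu\in\Z$. For $E\in\{X,Y\}$ put
\begin{gather*}
\|v\|_{E,J}=\sup_J\|v\|_E+\max_{|\nu|\le N^{200}}\<\nu\>\|v^{(\nu)}\|_E,\\
[F]_{E,J}=\sup_{J'\subset J}\ \sup_{\nu\in\Z}\Big\|\int_{J'}e^{-\bi\nu t}S(-t)F\,dt\Big\|_E ,
\end{gather*}
where $J'$ runs over subintervals.

A process is \emph{tame} if the supremum of its $H^{\bs+1}$-norm has all $L^p(\P)$-norms bounded by $C_pN^C$. For a large constant $A$, its frequencies $|k|>N^A$ then contribute $\prec N^{-500}$ in $X$ and $Y$. All processes below are tame, by Lemma \ref{high}, and we discard these frequencies without comment.

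\subsection{Moment equations}
Let $z(t)=U(t,0)v$ and $p\ge1$. We view
\[
\Gamma(t;\bk,\bl)=\E\prod_{j\le p}z_{k_j}(t)\bar z_{l_j}(t)
\]
as a Hilbert--Schmidt operator on $\ell^2(\Z^3)^{\otimes p}$. It is symmetric, meaning invariant under permutations of $\bk$ and of $\bl$. Let $\TT_q$ be the sum of the multiplications by $e_q$ in the $p$ factors. It\^o's formula gives $\partial_t\Gamma=\LL\Gamma$, where
\[
\LL=-\bi\Omega-\tfrac12\BB^*\BB,\qquad\Omega=\sum_j(|k_j|^2-|l_j|^2),\qquad\BB\Gamma=(c_q[\TT_q,\Gamma])_q .
\]
The operator $\BB$ is bounded and of finite range. The semigroup is an average of unitary conjugations, so it preserves positivity and trace. Its entries are expectations of products of entries of $U$. By \eqref{heat}, for every $B$,
\begin{equation}\label{entry}
|e^{t\LL}(\bk,\bl;\bk',\bl')|\lesssim e^{-B|(\bk,\bl)-(\bk',\bl')|/\sqrt{1+t}} .
\end{equation}
Let $d(\bk,\bl)=\min_\pi\max_j|k_j-l_{\pi(j)}|$, the minimum being over permutations. Let $\Pi$ be the restriction to the \emph{paired} configurations, those with $d=0$. For $H\subset\Z^3$, define $\TT_{q,H}$ like $\TT_q$, with $e_qP_H$ in place of $e_q$. By Parseval's identity,
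\[
\DD(\Gamma):=\frac1{2\pi}\int_0^{2\pi}\|\BB e^{-\bi t\Omega}\Gamma\|^2dt=\sum_qc_q^2\sum_H\|[\TT_{q,H},\Gamma]\|^2\lesssim\|\Gamma\|^2,
\]
where $H$ runs over the planes $q\cdot k=\text{const}$. For symmetric $\Gamma$, let $g(\bk)$ be $\Gamma(\bk,\bk)$ times the number of distinct permutations of $\bk$.

\begin{lm}\label{coer}
There is $c=c(p)>0$ such that, for all $\Gamma$,
\[
c\|(1-\Pi)\Gamma\|^2\le\DD(\Gamma),\qquad\|e^{2\pi\LL}\Gamma\|^2\le\|\Gamma\|^2-c\DD(\Gamma).
\]
If $\Gamma$ is symmetric, then $\|\Pi\Gamma\|\simeq\|g\|_{\ell^2}$ and $\|\nabla g\|_{\ell^2}^2\lesssim\DD(\Gamma)$.
\end{lm}

\begin{proof}
Let $H$ run over the planes normal to $q$, or over single points. We have $[\TT_{q,H},\TT_{q,H}^*]=\TT_{0,H+q}-\TT_{0,H}$. The commutator of this operator with $\Gamma$ multiplies $\Gamma(\bk,\bl)$ by $\chi(H+q)-\chi(H)$, where
\[
\chi(H)=\#\{j:k_j\in H\}-\#\{j:l_j\in H\}.
\]
This function is integer valued and finitely supported. Unless it vanishes identically, one of these differences has modulus at least one. The Jacobi identity and $\|\TT_{q,H}\|\le p$ give
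\begin{equation}\label{jac}
\|1_{\chi\not\equiv0}\Gamma\|^2\lesssim\sum_H\big(\|[\TT_{q,H},\Gamma]\|^2+\|[\TT_{q,H}^*,\Gamma]\|^2\big).
\end{equation}

Apply this to the three families of coordinate planes. Let $\Gamma'$ be the restriction of $\Gamma$ to the set where all three functions $\chi$ vanish. Then $\|\Gamma-\Gamma'\|^2\lesssim\DD(\Gamma)$, and hence $\DD(\Gamma')\lesssim\DD(\Gamma)$. Moreover $\Gamma'$ commutes with $\vartheta^{\otimes p}$ for every multiplier $\vartheta(k)=\vartheta_1(k^1)\vartheta_2(k^2)\vartheta_3(k^3)$. Let the values of the $\vartheta_i$ be independent uniform phases. For $q=\pm(1,1,1)$ the variables $\vartheta(k+q)\bar\vartheta(k)$, $k\in\Z^3$, are orthonormal. Conjugating by $\vartheta^{\otimes p}$ and averaging, we get
\[
\|[\TT_{q,H},\Gamma']\|^2=\sum_{k\in H}\|[\TT_{q,\{k\}},\Gamma']\|^2 .
\]
Now \eqref{jac} for single points gives $\|(1-\Pi)\Gamma'\|^2\lesssim\DD(\Gamma)$, and the first claim follows.

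For the second claim, note that $\frac d{dt}\|e^{t\LL}\Gamma\|^2=-\|\BB e^{t\LL}\Gamma\|^2$. Duhamel's formula around $e^{-\bi t\Omega}$ gives $\DD(\Gamma)\lesssim\int_0^{2\pi}\|\BB e^{t\LL}\Gamma\|^2dt$, as in \cite{Har}.

Finally, $\DD(\Pi\Gamma)\lesssim\DD(\Gamma)$ by the first claim. In the occupation number basis of the symmetric tensors, $\Pi\Gamma$ is diagonal with eigenvalues $g$. In that basis $\TT_{q,H}$ has an entry at least one for each move of one particle from $H$ by $q$. So $\|\nabla g\|^2\lesssim\DD(\Pi\Gamma)$.
\end{proof}

\begin{prop}\label{mix}
For $t\ge1$ we have
\begin{align}
|\Gamma(t;\bk,\bl)|&\lesssim(e^{-ct}+e^{-cd(\bk,\bl)})\|v\|^{2p},\label{decor}\\
\E|z_k(t)|^{2p}&\lesssim t^{-3p/2}\|v\|^{2p}.\label{deloc}
\end{align}
For every symmetric operator $\Gamma_0\ge0$,
\begin{equation}\label{nash}
\|e^{t\LL}\Gamma_0\|+\|e^{t\LL^*}\Gamma_0\|\lesssim t^{-3p/4}\operatorname{tr}\Gamma_0 .
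\end{equation}
\end{prop}

\begin{proof}
Let $\|v\|=1$. Lemma \ref{coer} gives $\|e^{2\pi\LL}(1-\Pi)\|<1$. Conjugation by $\phi=e^{\epsilon\min(d,D)}$ changes $\LL$ by $O(\epsilon)$ in norm, uniformly in $D$ (cf. \cite{CT}). So this contraction survives for small $\epsilon$. Since $\phi\Pi=\Pi$, the numbers $a_n=\|\phi\Gamma(2\pi n)\|$ satisfy $a_{n+1}\le\vartheta a_n+C$ with $\vartheta<1$. Thus $\|\phi\Gamma(t)\|\lesssim e^{-ct}e^{\epsilon D}+1$. Taking $D=d(\bk,\bl)$ proves \eqref{decor}.

If $\Gamma_0\ge0$ has trace one, then $\|g\|_{\ell^1}\le p!$. Nash's inequality on $\Z^{3p}$,
\[
\|g\|_{\ell^2}^{2+4/(3p)}\lesssim\|\nabla g\|_{\ell^2}^2\|g\|_{\ell^1}^{4/(3p)},
\]
and Lemma \ref{coer} give $\|\Gamma_0\|^{2+4/(3p)}\lesssim\DD(\Gamma_0)$. Hence $b_n=\|e^{2\pi n\LL}\Gamma_0\|^2$ obeys $b_{n+1}\le b_n-cb_n^{1+2/(3p)}$, and $b_n\lesssim n^{-3p/2}$. The adjoint only differs by the sign of $\Omega$. This proves \eqref{nash}. For \eqref{deloc}, pair $e^{t\LL/2}\Gamma(0)$ with the image under $e^{t\LL^*/2}$ of the projection onto $e_k^{\otimes p}$.
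\end{proof}

\subsection{Forced linear equation}

\begin{lm}\label{lin}
Let $2\pi\le D\le3\tau$. Let $w$ solve $dw=(\bi\Delta w+F)dt+\bi w\circ dW$ on a grid interval $[t_0,t_0+D]$, where $w$ and $F$ are adapted and tame. Let $N^{-10}\le K\le N^6$. If $\|w(t_0)\|_E+\max_J[F]_{E,J}\prec K$ on some event, then $\|w\|_{E,J}\prec D^4K$ on that event. Moreover, on each period,
\begin{equation}\label{expand}
w(t)=\sum_{|\nu|\le N^{200}}e^{\bi\nu t}S(t)w^{(\nu)}+w'(t),\qquad\|P_Qw'\|_{L^4(J;L^2)}\prec N^{-40}\varpi_Q .
\end{equation}
\end{lm}

\begin{proof}
Let $\phi$ be a Fourier weight with $|\nabla\log\phi|\lesssim1/D$. Put $y=S(t-t_0)w(t_0)+\int_{t_0}^tS(t-s)F\,ds$ and $x=w-y$. Then
\[
dx=\big(\bi\Delta x-\tfrac\gamma2(x+y)\big)dt+\bi(x+y)\,dW.
\]
In It\^o's formula for $\|\phi x\|^2$, the terms quadratic in $x$ cancel up to commutators with $\phi$. So the drift and diffusion coefficients are $O(D^{-1}\|\phi x\|^2+D\|\phi y\|^2)$. The Burkholder and Gronwall inequalities bound $\sup\|\phi w\|$ by $CD\sup\|\phi y\|$ in $L^p(\P)$. Integrating by parts in the definition of $w^{(\nu)}$, we obtain for all $\nu\in\Z$
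\begin{equation}\label{weighted}
\Big\|\sup\|\phi w\|+\<\nu\>\|\phi w^{(\nu)}\|\Big\|_{L^p(\P)}\lesssim D^2\Big\|\,\|\phi w(t_0)\|+\max_J[\phi F]_{L^2,J}\Big\|_{L^p(\P)} .
\end{equation}
Switch off the datum, or the forcing, as soon as its norm exceeds $N^\epsilon K$. Then take $\phi=e^{-\operatorname{dist}(\cdot,Q)/N}$ for $E=X$, and $\phi=e^{-|\cdot-k|/D}$ for $E=Y$. This proves the first claim. The second follows from \eqref{weighted} and the Hausdorff--Young inequality in time.
\end{proof}

\section{SNLSE: Higher regularity and comparison estimates}
We now show that a bound on the averaged spectrum keeps $u$ close to a linear solution.

\subsection{Stopping time}
Multiplying $u$ by $e^{-2\bi\lambda t}$ replaces $|u|^2u$ by $\NN(u)=\NN(u,u,u)$, where $\NN(f_1,f_2,f_3)=f_1\bar f_2f_3-\<f_1,f_2\>f_3-\<f_3,f_2\>f_1$. We work in this gauge.

Fix a large grid time $T$. Put $\sigma=T$ unless $u$ exists on $[0,T]$ with $\|u(T)\|_{H^{\bs+1}}\le T^{\bs}$. Otherwise let $\sigma$ be the first time $t\ge T$ at which
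\[
\|u(t)\|_X\ge N\qquad\text{or}\qquad[\lambda1_{[0,t]}\NN(u)]_{X,J}\ge N^{-3/4}.
\]
Here $J$ is the current period and $N=\sqrt{t_J}$. No blow-up occurs up to time $\sigma$ if $\sigma>T$. After $\sigma$ we continue $u$ by the linear flow, or by zero if $\sigma=T$. The next lemma is proved in the appendix.

\begin{lm}\label{high}
All $L^p(\P)$-norms of $\sup_{[T,t]}\|u\|_{H^{\bs+1}}$ are at most $C_pt^C$. The linear flow is bounded on $H^{\bs+1}$ in the same sense.
\end{lm}

Put $n(t)=(|u_k(t)|^2)_k$ and $\tilde n(t)=G_{t^\delta}*n(t)$. For grid times $t\ge T$ define
\[
\EE_t=\{\sigma>t\}\cap\{\tilde n(s)\le A_0\omega_s^2\text{ for all grid times }s\in[T,t]\},
\]
and let $z_{[t]}=U(\cdot,t)u(t)1_{\EE_t}$. In Sections 3 and 4, $t_0$ is a grid time with $t_0\simeq N^2$ and $t_0\ge\frac32T$.

\subsection{Multilinear estimates}
From now on, $\bk=(k_1,\dots,k_4)$ without a partner $\bl$ is a quadruple with $k_1+k_3=k_2+k_4$. We regard it as the configuration $((k_1,k_3),(k_2,k_4))$. With $a=k_1-k_4$ and $b=k_3-k_4$, we have $\Omega=-2a\cdot b$ and $d(\bk)=\min(|a|,|b|)$. The form $\Lambda(f_1,\dots,f_4)=\<\NN(f_1,f_2,f_3),f_4\>$ has the kernel $\iota=1-1_{a=0}-1_{b=0}$. Let $\Lambda_\mu$ be its restriction to $\Omega=\mu$.

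The following lemma is proved in the appendix. Part (iv) is of the type treated by Heath-Brown \cite{HB}.

\begin{lm}\label{count}
Uniformly in $\mu$ and in the cubes, the number of $\bk$ with $k_j\in Q_j$ and $\Omega=\mu$ is
\begin{enumerate}
\item[(i)] $O(N^4)$ if one index is fixed;
\item[(ii)] $O(N^2)$ if two indices are fixed and $\iota\ne0$;
\item[(iii)] $O(N^{4-1/6})$ if one index and $q\cdot(k_i-k_j)$ are fixed, where $i\ne j$ and $q\ne0$ is a given lattice vector.
\end{enumerate}
{\rm(iv)} For $\varphi\in C_c(\mathbb R^6)$ and $\mu\in\Z$, as $N\to\infty$,
\[
N^{-4}\sum_{a\cdot b=\mu}\varphi\Big(\frac aN,\frac bN\Big)\to\frac1{\zeta(3)}\sum_{j\mid\mu}\frac1{j^2}\iint\varphi\,\boldsymbol\delta(a\cdot b)\,da\,db .
\]
\end{lm}

A \emph{test function} of width $\rho$, where $L\le\rho\lesssim N$, is a real deterministic sequence with
\[
|m_k|+\rho|\nabla m_k|\lesssim\rho^{-3}e^{-|k-k_0|/\rho}
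\]
for some $|k_0|\le N^A$. Put $\omega_*=\omega(k_0)$ and $\mm=(N/\rho)^3\omega_*^2$. The nonlinear contribution to the derivative of $\sum_km_k|u_k|^2$ is $\lambda\QQ_m(u)$, where
\begin{gather*}
\QQ_m(u)=-2\operatorname{Im}\Lambda(u,u,u,mu)=\sum_\bk\KK(\bk)u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4},\\
\KK(\bk)=-\tfrac\bi2(m_{k_1}-m_{k_2}+m_{k_3}-m_{k_4}).
\end{gather*}
Let $\Xi$ denote the product of $\omega$ over all indices of a configuration. For $1\le D\le\rho$ and all $\mu$,
\begin{equation}\label{near}
\sum_{d(\bk)\le D}|\KK|\<\Omega-\mu\>^{-1}\Xi\prec D^4N^{-1}\rho^{-1}\omega_*^2 .
\end{equation}
To see this, let $0<|k_1-k_2|\le D$. The sum of $|m_{k_1}-m_{k_2}|\omega(k_2)^2$ over $k_2$ is $O(D\rho^{-1}\omega_*^2)$. A fixed value of $\Omega$ confines $k_3$ to a plane, on which $\omega^2$ has sum $O(N^{-1})$. The other terms are symmetric. Here and below, $\Omega$ takes at most $CN^9$ values on given cubes, so summing over its values costs a logarithm.

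Inserting \eqref{expand} and using Cauchy--Schwarz on each cube gives
\begin{equation}\label{pair}
\Big|\int_{J'}\<F,mv\>dt\Big|\prec(N/\rho)^{3/2}\omega_*^2\min\big([F]_{X,J}\|v\|_{Y,J},\ [F]_{Y,J}\|v\|_{X,J}\big).
\end{equation}
For $0<|a|\le L$ we also have
\begin{equation}\label{kato}
\Big\|\sum_km_kv_k\bar v_{k+a}\Big\|_{L^2(J)}\prec\rho^{-1/2}\omega_*^2\|v\|_{Y,J}^2 .
\end{equation}
Indeed, for fixed $\nu,\nu'$ in \eqref{expand}, different planes $a\cdot k=\text{const}$ give orthogonal functions of time. The sum of $|m|\omega^2$ is $O(\rho^{-1}\omega_*^2)$ on each plane and $O(\omega_*^2)$ in total. Only the size of $m$ is used here. In \eqref{pair} and \eqref{kato} we omit the remainders from \eqref{expand}, which are far smaller than the main terms in all applications.

We call $z=z_{[s]}$ \emph{mixed} on $J$ if $t_J\ge s+L$ and $\|z\|_{Y,J}\prec1$.

\begin{lm}\label{multi}
Let $z$ be mixed on $J$, and let $J'\subset J$.
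\begin{enumerate}
\item[(a)] Suppose $j\le2$ of the arguments $v_i$ equal $z$. Suppose the others satisfy \eqref{expand} and $\|v_i\|_{X,J}\prec K_i$, with $N^{-3}\le K_i\le N$. Then
\[
[\NN(v_1,v_2,v_3)]_{X,J}\prec N^{1-j}\prod K_i,\quad\int_{J'}\Lambda(v_1,v_2,v_3,mv_4)dt\prec N^{1-j}\mm\prod K_i .
\]
\item[(b)] $[\NN(z)]_{Y,J}\prec N^{-1}$ and $\int_{J'}\QQ_m(z)dt\prec N^{-1}\rho^{-1}\omega_*^2$.
\end{enumerate}
\end{lm}

\begin{proof}
\emph{Step 1: reduction.} Insert \eqref{expand} and split into cubes, using \eqref{conv}. On cubes $|\Lambda|\lesssim N^3\prod\|f_i\|$, so the remainders are harmless. The time integrals are $O(\<\Omega-\mu\>^{-1})$ for suitable integers $\mu$. Up to logarithms it therefore suffices to bound $\Lambda_\mu(f_1,\dots,f_4)$ on cubes. Each $f_i$ is either an arbitrary function with $\|f_i\|\le1$, or a random one of the form $\<\nu\>\varpi_Q^{-1}\vartheta P_Qz^{(\nu)}$ with a deterministic multiplier $|\vartheta|\le1$.

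The Fourier coefficients of the random functions are $\prec N^{-3/2}$. Their joint moments, with equally many conjugated and unconjugated factors, are negligible unless $d(\bk,\bl)\le L$. Indeed, $z^{(\nu)}=V^{(\nu)}z(t_J)$ with $V^{(\nu)}$ independent of $z(t_J)$. By \eqref{weighted}, the entries $V^{(\nu)}_{kl}$ are $O(e^{-|k-l|})$ in every $L^p(\P)$. So the claim follows from \eqref{decor}.

Consider a polynomial in the random functions. Suppose its kernel $K$ vanishes whenever a conjugated and an unconjugated index are within distance $L$. If its degree is $j$, then it is
\begin{equation}\label{khin}
\prec N^{-3j/2}\|K\|_{\ell^2}.
\end{equation}
To prove this, expand the $2p$-th moment, and fix a matching of the indices together with their differences. Each summation variable then occurs in exactly two different copies of $K$, and Cauchy--Schwarz applies. In particular $\|S(t)f\|_{L^\infty_{t,x}}\prec1$ for a random $f$, by a net argument.

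\emph{Step 2: $j=0,1$.} Bourgain and Demeter \cite{BD15} proved that, for $p\ge10/3$ and $f$ with frequencies in a cube of side $N$,
\[
\|S(t)f\|_{L^p([0,2\pi]\times\mathbb T^3)}\lesssim_\epsilon N^{3/2-5/p+\epsilon}\|f\|.
\]
Write $\Lambda_\mu$ as a Fourier coefficient in time of $\Lambda(S(t)f_1,\dots,S(t)f_4)$. H\"older's inequality with exponents $(4,4,4,4)$ gives $N^{1+\epsilon}$. With exponents $(\infty,3,3,3)$ and one random function it gives $N^\epsilon$.

\emph{Step 3: $j=2$.} We must show that the matrix $M$ in the two remaining indices has norm $\prec N^{-1}$. Consider first the terms in which the random indices have opposite conjugation and are within distance $L$. By Schur's test and Lemma \ref{count}(ii), they contribute $\prec N^2N^{-3}$.

For the rest, expand $\E\operatorname{tr}(MM^*)^p$ and fix a matching of the $4p$ random indices. Matched indices lie in different factors. Choose the first matrix index, in $O(N^3)$ ways, and go around the trace. Suppose a factor has $i\in\{0,1,2\}$ random indices that are not matched to earlier factors. By Lemma \ref{count} it admits $O(L^6N^{2i})$ choices. The numbers $i$ add up to $2p$. The moment is thus $\prec N^3N^{4p}N^{-6p}$ for every $p$, which proves (a).

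\emph{Step 4: proof of (b).} Fix $k_4$. The terms with $d(\bk)>L$ contribute $\prec N^2N^{-9/2}$, by \eqref{khin} and Lemma \ref{count}(i). The others contribute as much, by Lemma \ref{count}(ii). This is the first bound. In $\QQ_m$, the terms with $d(\bk)>L$ contribute $\prec N^{-1}\rho^{-3/2}\omega_*^2$ by \eqref{khin}, and the others are covered by \eqref{near}.
\end{proof}

\subsection{Comparison with the linear flow}

\begin{prop}\label{comp}
On $\EE_{t_0}$ we have $\sigma>t_0+2\tau$ up to negligible probability. On this event, for every period $J\subset[t_0,t_0+2\tau]$,
\begin{equation}\label{good}
[\NN(u)]_{X,J}\prec N^{-1},\qquad\|u\|_{Y,J}+\|z_{[t_0]}\|_{Y,J}\prec1 .
\end{equation}
For subintervals $J'$ of the period starting at $t_0$,
\begin{equation}\label{flux}
\int_{J'}\QQ_m(u)dt\prec N^{-1/2}\rho^{-3/2}\omega_*^2\lesssim N^{-2}\mm .
\end{equation}
\end{prop}

\begin{proof}
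Put $z=z_{[t_0-\tau]}$ and fix $k$. The bound on $\tilde n(t_0-\tau)$ shows that the part of $u(t_0-\tau)$ within distance $L\sqrt\tau$ of $k$ has squared norm $O(L^3\tau^{3/2}\omega(k)^2)$. By \eqref{deloc}, it contributes $\prec\omega(k)$ to $z_k(t_J)$. The other part contributes negligibly, by \eqref{heat}. Lemma \ref{lin} now shows that $z$ is mixed on $J$.

The difference $w=u-z$ has the forcing $\bi\lambda1_{[0,\sigma]}\NN(u)$, so $\|w\|_{X,J}\prec K:=\tau^4N^{-3/4}$. By Lemma \ref{multi},
\[
[\NN(u)]_{X,J}\prec N^{-1}+N^{-1}K+K^2+NK^3\lesssim N^{-1}.
\]
Also $\|u\|_{X,J}\prec1$. So neither condition defining $\sigma$ is met on $J$.

We use this at both $t_0-\tau$ and $t_0$. Lemma \ref{lin} then gives $\|w\|_{X,J}\prec\tau^4N^{-1}$, and Lemma \ref{multi} gives
\begin{equation}\label{second}
[\NN(u)-\NN(z)]_{X,J}\prec\tau^{12}N^{-2}.
\end{equation}
Hence $[\NN(u)]_{Y,J}\prec\tau^{12}N^{-1/2}$, and the same holds on $[t_0-\tau,t_0]$. By Lemma \ref{lin} in $Y$, both $u-z$ and $u-z_{[t_0]}$ are $\prec\tau^{16}N^{-1/2}$ in $\|\cdot\|_{Y,J}$. This proves \eqref{good}.

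For \eqref{flux}, take instead $z=z_{[t_0-L]}$, which is mixed by \eqref{good}. The same estimates now lose only powers of $L$. Thus $\|w\|_{X,J}\prec N^{-1}$ and $[\NN(u)-\NN(z)]_{X,J}\prec N^{-2}$. Write
\[
\Lambda(u,u,u,mu)=\Lambda(z,z,z,mz)+\<\NN(u)-\NN(z),mu\>+\<\NN(z),mw\>,
\]
and apply Lemma \ref{multi}(b) and \eqref{pair}.
\end{proof}

\section{Local equilibrium and the collision term}
The bound \eqref{flux} has the critical size $N^{-2}\mm$ when $\rho\simeq N$, but it loses a factor $N^\epsilon$. We remove this loss by computing the leading term.

\subsection{Local equilibrium}

\begin{lm}\label{fluct}
Let $t_1\le t_2\le t\lesssim N^2$ be grid times, and let $\theta\simeq r^2$. Let $v$ solve the linear equation on $[t_1,t]$ with the forcing $\bi\lambda1_{[t_1,t_2]}\NN(v)$. Suppose that $\|v\|_{Y,J}\prec K$ on all periods, where $1\le K\le r$. With $m_s=G_{t-s+\theta}(k_0-\cdot)$,
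\begin{multline*}
(G_\theta*|v(t)|^2)(k_0)=(G_{t-t_1+\theta}*|v(t_1)|^2)(k_0)\\
+\lambda\int_{t_1}^{t_2}\QQ_{m_s}(v)ds+O_\prec(K^2r^{-1/2}\omega_*^2).
\end{multline*}
\end{lm}

\begin{proof}
By It\^o's formula, the error is the martingale
\begin{equation}\label{mart}
\bi\sum_qc_q\int_{t_1}^t\sum_k(m_s(k+q)-m_s(k))v_k\bar v_{k+q}\,d\beta_q .
\end{equation}
Put $\rho^2=t-s+\theta$. By \eqref{heat}, the functions $m_s$, $\rho\nabla m_s$, $\rho^2\partial_sm_s$ and $\rho^3\nabla\partial_sm_s$ are test functions of width $\rho$. On a period we write $m_s=m_{t_J}+\int_{t_J}^s\partial m$, so that estimates for fixed test functions apply. By \eqref{kato}, the quadratic variation is $\prec K^4\omega_*^4\int\rho^{-3}ds\lesssim K^4r^{-1}\omega_*^4$.
\end{proof}

For a sequence $n$, let $\Gamma^n(\bk,\bl)=\sum_\pi\prod_jn(k_j)1_{k_j=l_{\pi(j)}}$. These are the moments of independent complex Gaussians with variances $n$.

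\begin{prop}\label{equil}
Let $p\le3$, and let $\Gamma(t)$ be the moments of $z=z_{[t_0]}$ conditioned on $\FF_{t_0}$. On $\EE_{t_0}$, for $t\in[t_0+h,t_0+2\tau]$, we have entrywise
\[
|\Gamma(t)-\Gamma^{\tilde n(t_0)}|+|\BB\Gamma(t)|\prec r^{-1/2}\Xi .
\]
\end{prop}

\begin{proof}
\emph{Step 1: local averages.} Put $\bar n=G_N*n(t_0-N)$ and $\theta=t_0^\delta$. On $\EE_{t_0}$ we have $\bar n\lesssim\omega^2$ and $|\nabla\bar n|\lesssim N^{-1/2}\omega^2$. Consequently
\begin{equation}\label{stat}
|\BB\Gamma^{\bar n}|+|\LL\Gamma^{\bar n}|\lesssim N^{-1/2}\Xi .
\end{equation}
Apply Lemma \ref{fluct} from time $t_0-N$ to the process equal to $u$ before $t_0$ and to $z$ afterwards. By \eqref{flux}, the nonlinear term is $\prec N^{-1/4}\omega_*^2$. Thus, at grid times $s\in[t_0,t_0+2\tau]$,
\begin{equation}\label{aver}
G_\theta*|z(s)|^2=\bar n+O_\prec(r^{-1/2}\omega^2).
\end{equation}
This includes $\tilde n(t_0)$, so it suffices to compare $\Gamma(t)$ with $\Gamma^{\bar n}$.

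\emph{Step 2: a time with small dissipation.} Fix a configuration $(\bk,\bl)$. Let $\phi=\exp(-\operatorname{dist}/(L\sqrt h))$, where dist is the distance to the set of its permutations. Put $M=h^{3p/4}\Xi(\bk,\bl)$. By \eqref{good} and \eqref{decor}, $\|\phi\Gamma(s)\|\prec M$ for $s\in[t-\frac34h,t]$. Since $\phi^{\pm1}\BB\phi^{\mp1}=\BB+O(h^{-1/2})$, we have
\begin{gather*}
\tfrac d{ds}\|\phi\Gamma\|^2\le-\tfrac12\|\BB\phi\Gamma\|^2+Ch^{-1}\|\phi\Gamma\|^2,\\
\|(\partial_s+\bi\Omega)\phi\Gamma\|\lesssim\|\BB\phi\Gamma\|+h^{-1/2}\|\phi\Gamma\| .
\end{gather*}
By the first inequality, $\int_J\|\BB\phi\Gamma\|^2\prec M^2/h$ on some period $J\subset[t-\frac34h,t-\frac12h]$. By the second and Duhamel's formula, $\DD(\phi\Gamma(s))\prec M^2/h$ at $s=t_J$. Lemma \ref{coer} gives, at this time,
\[
\|\phi(1-\Pi)\Gamma\|+\|\phi\nabla g\|\prec h^{-1/2}M .
\]
Hence $\|\phi(g-G_\theta^{\otimes p}*g)\|\prec rh^{-1/2}M=r^{-1/2}M$. Next,
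\[
G_\theta^{\otimes p}*g=p!\,\E\big[(G_\theta*|z(s)|^2)^{\otimes p}\,\big|\,\FF_{t_0}\big]+O_\prec(r^{-3}\Xi),
\]
where the error comes from coinciding indices. The function $g$ associated with $\Gamma^{\bar n}$ is $p!\,\bar n^{\otimes p}$. So \eqref{aver} yields $\|\phi(\Gamma(s)-\Gamma^{\bar n})\|\prec r^{-1/2}M$.

\emph{Step 3: pointwise bound.} The entry $(\bk,\bl)$ of a symmetric operator is its pairing with a combination $\Gamma_0$ of four symmetric nonnegative operators of bounded trace. By \eqref{nash} and \eqref{entry}, $\|\phi^{-1}e^{(t-s)\LL^*}\Gamma_0\|\lesssim h^{-3p/4}$. So this entry of $e^{(t-s)\LL}(\Gamma(s)-\Gamma^{\bar n})$ is $\prec r^{-1/2}\Xi$. Finally, $|e^{(t-s)\LL}\Gamma^{\bar n}-\Gamma^{\bar n}|\lesssim h^CN^{-1/2}\Xi$ by \eqref{stat} and \eqref{entry}.
\end{proof}

\subsection{Second order expansion}
Define the discrete collision operator
\[
\CC_\gamma(n)(k)=\sum_{a,b\in\Z^3}\frac{2\gamma}{\gamma^2+(a\cdot b)^2}\,\RR(n;k,a,b).
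\]
By Lemma \ref{count}(i) and \eqref{conv},
\begin{equation}\label{coll}
|\CC_\gamma(n)|\lesssim N^{-2}\|n/\omega^2\|_{\ell^\infty}^3\,\omega^2,
\end{equation}
and the corresponding Lipschitz bound holds. There is no logarithmic loss here, because the kernel is summable in $a\cdot b$.

\begin{prop}\label{window}
Let $I=[t_0,t_0+\tau]$, and let $m$ have width $\rho\ge\sqrt N$. There is an $\FF_{t_0+\tau}$-measurable $\eta$, with $\E[\eta|\FF_{t_0-\tau}]=0$ and $\|\eta\|_{L^p(\P)}\lesssim\tau^6N^{-2}\mm$ for all $p$, such that on $\EE_{t_0}$
\[
\int_I\QQ_m(u)dt=\lambda\tau\sum_km_k\CC_\gamma(\tilde n(t_0-\tau))(k)+\eta+O_\prec(r^{-1/2}\tau N^{-2}\mm).
\]
\end{prop}

\begin{proof}
\emph{Step 1: expansion.} Let $z=z_{[t_0-\tau]}$, $z'=z_{[t_0]}$ and $y(t)=\bi\int_{t_0}^tU(t,s)\NN(z(s))ds$. In the norm $\|\cdot\|_{X,J}$, the processes $u-z$, $z'-z$ and $y$ are $\prec\tau^4N^{-1}$. By \eqref{second}, $u-z'-\lambda y$ is $\prec\tau^{16}N^{-2}$. Expand $\QQ_m(u)$ and $\QQ_m(z')$ around $z$. Lemma \ref{multi}(a) gives
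\[
\int_I\QQ_m(u)dt=Z_1+\lambda Z_2+O_\prec(\tau^CN^{-3}\mm),
\]
where $Z_1=\int_I\QQ_m(z')dt$ and $Z_2=\int_ID\QQ_m(z)\,y\,dt$. The same lemma shows that both are $\prec\tau^5N^{-2}\mm$. We take
\[
\eta=Z_1-\E[Z_1|\FF_{t_0}]+\lambda\big(Z_2-\E[Z_2|\FF_{t_0-\tau}]\big),
\]
and compute the two conditional expectations.

\emph{Step 2: the first order term.} On $[t_0,t_0+h]$, expand $z'$ around $z_{[t_0-L]}$, from which it differs by $\prec h^4N^{-1}$. This interval contributes $\prec h^5N^{-2}\mm=r^{-5}\tau N^{-2}\mm$.

The rest has conditional mean $\sum_\bk\KK\int_{t_0+h}^{t_0+\tau}\Gamma\,dt$, with $\Gamma$ as in Proposition \ref{equil} for $p=2$. The kernel vanishes if $d(\bk)=0$, and $\Gamma$ is negligible if $d(\bk)>L$. For $d(\bk)>0$, Proposition \ref{equil} and the equation $\bi\Omega\Gamma=-\partial_t\Gamma-\frac12\BB^*\BB\Gamma$ give
\[
\int\Gamma\,dt\prec\<\Omega\>^{-1}r^{-1/2}\tau\,\Xi .
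\]
By \eqref{near}, $\E[Z_1|\FF_{t_0}]\prec r^{-1/2}\tau N^{-2}\mm$.

\emph{Step 3: the memory kernel.} For $p=2$ we have $\LL=-\mathfrak a+\mathcal S$ with $\mathfrak a=2\gamma+\bi\Omega$. Here $\mathcal S$ is a real symmetric finite combination of shifts. Each shift moves two indices $k_i,k_j$ by $\pm q$, preserves the constraint $k_1+k_3=k_2+k_4$, and changes $\Omega$ by $\pm2q\cdot(k_i-k_j)+O(1)$. In particular $\LL$ equals its transpose. Write $\E'=\E[\,\cdot\,|\FF_{t_0-\tau}]$. By the Markov property,
\begin{equation}\label{z2}
\E'Z_2=\int_0^\tau\sum_\bk\chi_s(\bk)\,\E'Y_\bk(t_0+\tau-s)\,ds,\qquad\chi_s=\int_0^se^{t\LL}\KK\,dt,
\end{equation}
where $Y_\bk$ is the derivative of $z_{k_1}\bar z_{k_2}z_{k_3}\bar z_{k_4}$ in the direction $\bi\NN(z)$.

Let $\psi_s(\mathfrak a)=(1-e^{-s\mathfrak a})/\mathfrak a$. Two applications of Duhamel's formula give
\begin{gather*}
\chi_s=\psi_s(\mathfrak a)\KK+\chi_s'+\int_0^se^{(s-t)\LL}\mathcal S\chi_t'\,dt,\\
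\chi_s'(\bk)=\sum_{\bk'}\mathcal S(\bk,\bk')\frac{\psi_s(\mathfrak a)-\psi_s(\mathfrak a')}{\mathfrak a'-\mathfrak a}\KK(\bk').
\end{gather*}
The quotient, read as a derivative if $\mathfrak a=\mathfrak a'$, is $O(\<\Omega-\Omega'\>^{-1}(\<\Omega\>^{-1}+\<\Omega'\>^{-1}))$. This is also $O(\<\Omega'\>^{-1})$. Put $\Upsilon=\sum_j\prod_{i\ne j}\omega(k_i)^2$. Using \eqref{entry} together with Lemma \ref{count}(i), Lemma \ref{count}(iii) and \eqref{near}, respectively, we obtain
\begin{equation}\label{sums}
\begin{gathered}
\sum_\bk|\KK|\<\Omega\>^{-1}\Upsilon\prec N^{-2}\mm,\qquad\sum_\bk|\chi_s-\psi_s\KK|\Upsilon\prec\tau^CN^{-2-1/6}\mm,\\
\sum_{d(\bk)\le L}|\chi_s|\,\Xi\prec\tau^CN^{-2}\mm .
\end{gathered}
\end{equation}

\emph{Step 4: the sixth moments.} By symmetry it suffices to study $\E'[z_{k_1}\bar z_{k_2}z_{k_3}\overline{\NN(z)_{k_4}}]$. This is a sum of sixth moments over $l_1-l_2+l_3=k_4$.

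Suppose $d(\bk)>L$. By \eqref{decor}, a term is negligible unless $k_2$ is matched with $l_2$, and $\{k_1,k_3\}$ with $\{l_1,l_3\}$, within distance $L$. There are $O(L^6)$ such terms. Proposition \ref{equil} gives
\[
\E'Y_\bk=-2\bi\RR+O_\prec(r^{-1/2}\Upsilon),\qquad\RR=\RR(\tilde n(t_0-\tau);k_4,a,b).
\]

Suppose $d(\bk)\le L$. The terms in which $l_2$ is farther than $L$ from both $l_1$ and $l_3$ are treated as before, and contribute $\prec N^{-3}\Xi$. The remaining part of $\NN(z)_{k_4}$ equals
\[
2\sum_{0<|a'|\le L}z_{k_4-a'}\sum_lz_{l+a'}\bar z_l+O_\prec(N^{-3}\omega(k_4)).
\]
By \eqref{kato}, summed over cubes, the inner sum is $\prec N^{-1/2}$ in $L^2(J)$. Thus $\int_I|\E'Y_\bk|\,dt\prec\tau N^{-1/2}\Xi$. For these $\bk$ we also have $|\RR|\lesssim N^{-3}\Xi$.

Insert these estimates and \eqref{sums} into \eqref{z2}, and use $\int_0^\tau\psi_sds=\tau/\mathfrak a+O(\<\Omega\>^{-1})$. Up to $O_\prec(r^{-1/2}\tau N^{-2}\mm)$, we find
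\[
\E'Z_2=-\tau\sum_\bk\frac{(m_{k_1}-m_{k_2}+m_{k_3}-m_{k_4})\RR}{2\gamma+\bi\Omega}=4\tau\sum_\bk\frac{2\gamma\,m_{k_4}\RR}{4\gamma^2+\Omega^2}.
\]
For the last step, note that $\RR$ and $\Omega$ are even under $k_1\leftrightarrow k_3$ and $k_2\leftrightarrow k_4$, and odd under $(k_1,k_3)\leftrightarrow(k_2,k_4)$. Since $\Omega=-2a\cdot b$, this is the stated term.
\end{proof}

\section{Global regularity and kinetic limit}
We sum the window estimates, close the bootstrap, and identify the limit.

\subsection{Decomposition of the spectrum}

\begin{prop}\label{boot}
There is $\lambda_1>0$, depending only on $W$ and $\bs$, such that
\[
\P(\EE_{t-2\pi}\setminus\EE_t)\le C_Bt^{-B}
\]
for $|\lambda|\le\lambda_1$, all $B$ and all grid times $t\ge2RT$. Moreover, let $N=\sqrt t$ and let $t_1\in[t/R,t]$ be a grid time. On $\EE_{t-2\pi}$,
\begin{multline}\label{duh}
\tilde n(t)=G_{t-t_1+t^\delta-t_1^\delta}*\tilde n(t_1)\\
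+\lambda^2\tau\sum_{t_0}G_{t-t_0+t^\delta}*\CC_\gamma(\tilde n(t_0-\tau))+O_\prec(r^{-1/20}\omega^2),
\end{multline}
where $t_0$ runs over $t_1,t_1+\tau,\dots$ subject to $t-t_0\ge N^2r^{-1/5}$.
\end{prop}

\begin{proof}
By Proposition \ref{comp}, we may assume $\sigma>t$ and apply Lemma \ref{fluct} to $u$ with $K=1$ and $\theta=t^\delta$. By \eqref{flux}, the final interval not covered by the windows contributes
\[
\prec\omega_*^2\int_0^{N^2r^{-1/5}}N^{-1/2}s^{-3/4}ds\lesssim r^{-1/20}\omega_*^2 .
\]
On each of the $O(N^2/\tau)$ windows, $\rho\ge Nr^{-1/10}$, and so $\mm\lesssim r^{3/10}\omega_*^2$. Replacing $m_s$ by $m_{t_0}$ there costs $\tau^2\rho^{-2}N^{-2}\mm$, by \eqref{flux}. The errors in Proposition \ref{window} add up to $\prec r^{-1/5}\omega_*^2$. The variables $\eta$ of the even windows are martingale differences, and so are those of the odd windows. By Burkholder's inequality their sum is $\prec\tau^7N^{-1}\omega_*^2$. This proves \eqref{duh} for $|k_0|\le N^A$. Larger frequencies are covered by Lemma \ref{high}.

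Now let $t_1$ be the first grid time after $t/R$. Since $\tilde n(t_1)$ has sum one, \eqref{forget} and \eqref{coll} give, up to negligible probability,
\[
\tilde n(t)\le\big(C_0+2C_0A_0R^{-1/2}+C\lambda^2A_0^3+o(1)\big)\omega_t^2 .
\]
The first two terms add up to $A_0/2$. So $\tilde n(t)\le A_0\omega_t^2$ for small $\lambda$ and large $t$.
\end{proof}

\begin{lm}\label{start}
Given $\varPsi$ and $\varepsilon>0$, for every sufficiently large $T$ there is $\lambda_0>0$ such that $\P(\EE_t)\ge1-\varepsilon$ for $|\lambda|\le\lambda_0$ and all grid times $t\in[T,3RT]$.
\end{lm}

\begin{proof}
Let $z=U(\cdot,0)\varPsi$, let $t\ge T$ be a grid time, and put $N=\sqrt t$. By \eqref{heat} and the smoothness of $\varPsi$, frequencies $|k|>NL$ are negligible up to time $2t$, with any polynomial weight. By \eqref{forget}, the mean of $G_{t^\delta}*|z(t)|^2$ is at most $(C_0+o(1))\omega_t^2$.

Its fluctuation is the martingale \eqref{mart}, started at time zero. Up to time $N^2r^{-1/6}$, mass conservation bounds the quadratic variation by $Cr^{-1/6}N^{-6}$. Afterwards $\|z\|_{Y,J}\prec r^{1/8}$, by \eqref{deloc} and Lemma \ref{lin}, so Lemma \ref{fluct} applies. Hence, up to negligible probability, $G_{t^\delta}*|z(t)|^2\le2C_0\omega_t^2$ and $\|z\|_{X,J}\le N/2$ on the period starting at $t$. Also $\E\|z(T)\|_{H^{\bs+1}}^2\lesssim T^{\bs+1}$.

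So for large $T$, with probability at least $1-\varepsilon/2$, the process $z$ satisfies all the bounds defining $\EE_t$, $t\le3RT$, with a factor two to spare. Fix such a $T$. As $\lambda\to0$, the solution of \eqref{snls} converges to $z$ in probability in $C([0,4RT];H^{\bs+1})$, by Gronwall's inequality and stopping. In particular $\lambda\NN(u)\to0$ there, and the claim follows.
\end{proof}

\subsection{Kinetic limit}

\begin{tm}\label{main}
Let Assumption \ref{noise} hold and let $\bs\ge10$ be an integer. There is $\lambda_*>0$ such that, for $|\lambda|\le\lambda_*$, Eq. \eqref{wke} has exactly one continuous mild solution on $(0,\infty)\times\mathbb R^3$ with
\begin{equation}\label{class}
0\le f(t)\le A_0\omega_t^2,\qquad\int f(t)\,d\xi=1.
\end{equation}
It has the form $t^{-3/2}\Phi_\lambda(\xi/\sqrt t)$.

For every $\varPsi\in C^\infty(\mathbb T^3)$ with $\|\varPsi\|=1$ and every $\varepsilon>0$, there is $\lambda_0\in(0,\lambda_*]$ with the following property. If $|\lambda|\le\lambda_0$, then with probability at least $1-\varepsilon$:
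\begin{enumerate}
\item[(i)] the solution of \eqref{snls} is global and smooth in space, and $\max_k|u_k(t)|=t^{-3/4+o(1)}$ as $t\to\infty$;
\item[(ii)] for every continuous $\varphi$ with $|\varphi(\xi)|\lesssim\<\xi\>^{2\bs-6}$,
\[
\lim_{t\to\infty}\sum_k\varphi(k/\sqrt t)|u_k(t)|^2=\int\varphi\,\Phi_\lambda\,d\xi;
\]
\item[(iii)] for $0<\alpha\le\bs-3$,
\[
\lim_{t\to\infty}t^{-\alpha}\|u(t)\|_{H^\alpha}^2=\int|\xi|^{2\alpha}\Phi_\lambda\,d\xi\in(0,\infty).
\]
\end{enumerate}
\end{tm}

\begin{proof}
By Proposition \ref{boot} and Lemma \ref{start}, we can choose first $T$ and then $\lambda_0$ so that $\EE_\infty=\bigcap_t\EE_t$ has probability at least $1-\varepsilon$. On this event $\sigma=\infty$, so the solution is global. By Borel--Cantelli, almost surely on $\EE_\infty$, the error in \eqref{duh} is $o(\omega^2)$ uniformly in $t_1$. Likewise \eqref{good} gives the upper bound in (i).

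\emph{Compactness.} Fix such a path. Put $f_M(t,\xi)=M^{3/2}\tilde n(Mt,\sqrt M\xi)$, evaluated at the nearest grid time and lattice point. By \eqref{duh}, \eqref{coll} and \eqref{heat}, this family is asymptotically equicontinuous on compact sets as $M\to\infty$. Every locally uniform limit $f$ satisfies \eqref{class}. Lemma \ref{count}(i) allows us to truncate the sums in $\CC_\gamma$ uniformly. By Lemma \ref{count}(iv), the rescaled collision term then converges to $\CC(f)$ times
\[
\frac1{\zeta(3)}\sum_{j\ge1}\frac1{j^2}\sum_{\mu\in j\Z}\frac{2\gamma}{\gamma^2+\mu^2}=\frac{2\pi}{\zeta(3)}\sum_{j\ge1}\frac{\coth(\pi\gamma/j)}{j^3}=\kappa .
\]
Passing to the limit in \eqref{duh} with the local central limit theorem, we get
\[
f(t)=e^{(t-t_1)\mathcal A}f(t_1)+\kappa\lambda^2\int_{t_1}^te^{(t-s)\mathcal A}\CC(f(s))\,ds .
\]

\emph{Uniqueness.} The bound \eqref{coll} and its Lipschitz version pass to $\CC$ by the same limit. Let $f$ and $f'$ be two solutions satisfying \eqref{class}, and put $D=\sup|f-f'|/\omega_t^2$. Their difference has integral zero. So \eqref{forget}, with $t_1=t/R$, gives
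\[
D\le(C_0R^{-1/2}+C\lambda^2A_0^2)D.
\]
As $C_0R^{-1/2}=1/8$, we get $D=0$ for small $\lambda$. The equation and \eqref{class} are invariant under $f\mapsto M^{3/2}f(Mt,\sqrt M\xi)$. Hence the solution is self-similar, and the whole family $f_M$ converges to it. Its existence for $|\lambda|\le\lambda_*$ follows by running the argument with $\varPsi=1$ and $\varepsilon=1/2$.

\emph{Conclusion.} For $\varphi\in C_c^\infty$, replacing $\tilde n$ by $n$ changes the sum in (ii) by $o(1)$. By Jensen's inequality, $\sum_k\<k/\sqrt t\>^{2\bs-4}n_k(t)$ is bounded by the same sum for $\tilde n$, and hence by a constant. This proves (ii) along grid times.

Let $\varphi\in C_c^\infty$ or $\varphi=\<\xi\>^{2\bs-4}$. On one period, $\sum_k\varphi(k/N)|u_k|^2$ varies by $\prec N^{-1}$. For the noise terms this follows from It\^o's formula and $\|u\|_{Y,J}\prec1$. For the nonlinear term it follows from $[\NN(u)]_{X,J}\prec N^{-1}$ and \eqref{expand}. So (ii) holds for all times. It implies (iii) and the lower bound in (i).
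\end{proof}

\begin{rk}
The collisions are visible in the limit. Suppose that $\mathcal A$ is a multiple of the Laplacian, so that $\Phi_0=Ce^{-c|\xi|^2}$. For $a\cdot b=0$,
\[
\RR(\Phi_0;0,a,b)=C^3e^{-c|a|^2-c|b|^2}(1-e^{-c|a|^2})(1-e^{-c|b|^2}).
\]
Thus $\CC(\Phi_0)(0)>0$, and $\Phi_\lambda\ne\Phi_0$ for every $\lambda\ne0$.
\end{rk}

\begin{rk}
By (ii), the mass of $u(t)$ outside $|k|\le M\sqrt t$ tends to $\int_{|\xi|>M}\Phi_\lambda$. So on the order of $t^{3/2}$ Fourier modes are necessary and sufficient to represent $u(t)$ with a fixed $L^2$-accuracy. This determines how the truncation in a spectral scheme such as that of \cite{Cui} must grow with time. We do not prove error estimates for those schemes. Large coupling, the exceptional event in Theorem \ref{main}, and other dimensions remain open.
\end{rk}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{high}]
We use a modified energy, as in \cite{CHL17}. Before $\sigma$ we have $\|u(t)\|_{H^4}\lesssim t^3$. For $5\le j\le\bs+1$, consider
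\[
V_j=\sum_{|\beta|=j-1}\Big(\|\nabla\partial^\beta u\|^2-\lambda\operatorname{Re}\int u^2(\partial^\beta\bar u)^2\Big).
\]
In It\^o's formula, the only terms with two derivatives of order $j$ are
\[
\pm2\lambda\operatorname{Re}\,\bi\int u^2(\nabla\partial^\beta\bar u)^2.
\]
One comes from the nonlinearity acting on the first term of $V_j$. The other comes from the Laplacian acting on the second term, after an integration by parts. They cancel. The noise gives no such term, since it is real and of Stratonovich type.

By the Leibniz rule and Sobolev embedding, the drift and diffusion coefficients of $V_j$ are therefore $O((1+\|u\|_{H^j})(1+\|u\|_{H^{j-1}})^6)$. The correction term in $V_j$ is $O(\|u\|_{H^{j-1}}^4)$. After localization, the Burkholder and Young inequalities turn polynomial moment bounds for $\sup\|u\|_{H^{j-1}}$ into such bounds for $\sup\|u\|_{H^j}$. We conclude by induction on $j$.

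For the linear flow, and after $\sigma$, the coefficients in $d\|u\|_{H^j}^2$ are $O(\|u\|_{H^j}\|u\|_{H^{j-1}})$. The same induction applies, starting from mass conservation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
Fix two indices. If they have the same conjugation, a third index lies on a sphere. Otherwise it lies on a plane, unless the two indices coincide, in which case $\iota\ne0$ leaves one quadruple. This proves (ii).

For the rest, fix $k_4$ by symmetry, so that $a$ and $b$ range over cubes. The value $a=0$ contributes $O(N^3)$. For $a\ne0$ let $a'=a/\gcd(a)$ and $D(a)=\min(N,|a'|)$. The solutions $b$ of $a\cdot b=\text{const}$ form at most one coset of a planar lattice of covolume $|a'|$. So a cube contains $O(N^2/D(a))$ of them. A primitive vector with $|a'|\le N$ has $O(N/|a'|)$ multiples in any cube. Hence
\[
\sum_aD(a)^{-1}\lesssim N^2,\qquad\sum_aD(a)^{-2}\lesssim N\log N .
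\]
The first bound gives (i). By the second and Cauchy--Schwarz, a set $E$ of nonzero values of $a$ contributes $O(N^2(|E|N\log N)^{1/2})$.

Let $E_M$ be the set of $a$ that are orthogonal to a nonzero lattice vector of length at most $M$. Then $|E_M|\lesssim M^3N^2$. In (iii), up to exchanging $a$ and $b$, either $q\cdot a$ or $q\cdot(b\pm a)$ is prescribed. In the first case $a$ lies in a set of size $O(N^2)$. In the second case, for $a\notin E_M$, the vector $b$ lies on a lattice line with spacing greater than $M$, which leaves $O(N/M)$ choices. Taking $M=N^{1/5}$ proves (iii).

For (iv), the values $|a|\le\epsilon N$ contribute $O(\epsilon^2N^4+N^3)$. Those with $\gcd(a)>M$ contribute $O(N^4/M)$, and $E_M$ contributes $o(N^4)$ for fixed $M$. For the remaining $a$, put $j=\gcd(a)$. There are solutions exactly when $j\mid\mu$. Their lattice has covolume $|a|/j$ and covering radius $O(N/M)$. So the sum over $b$ is a Riemann sum, equal to
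\[
\frac{jN^2}{|a|}\Big(\int_{a^\perp}\varphi(a/N,\cdot)+o(1)\Big)
\]
as $N\to\infty$ and then $M\to\infty$. The lattice points with $\gcd(a)=j$ are equidistributed with density $j^{-3}/\zeta(3)$. Summing over $a$ and $j$, and letting $\epsilon\to0$, proves (iv).
\end{proof}

\end{document}
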